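\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ve}{\varepsilon}
\newcommand{\mo}{\mathrm{mod}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
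\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Degenerate Callias-Type Operators and Matrix Models]{Degenerate Callias-Type Operators and the Ground States of Supersymmetric Matrix Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The supercharge of supersymmetric Yang--Mills quantum mechanics is a Dirac operator with a potential which vanishes on a non-compact cone, and it is not Fredholm. We compute its $L^2$-kernel for every compact semisimple gauge algebra. With sixteen supercharges the dimension of the kernel is the number of distinguished nilpotent orbits, as predicted by Kac and Smilga. With four or eight supercharges the kernel is zero. The main tool is a gluing formula, which expresses the low spectrum of a small mass deformation through the Levi subalgebras.
\end{abstract}
\maketitle

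\section{Introduction}

A Dirac operator with potential $D+\Phi$ on a complete manifold is of Callias type \cite{Ca} if the anticommutator $[D,\Phi]_+$ has order zero and $\Phi^2+[D,\Phi]_+$ is uniformly positive off a compact set. Such an operator is Fredholm. Braverman and Shi \cite{BS} showed that its index is unchanged by non-compact cobordisms, and deduced a gluing formula which distributes the index among simpler manifolds. Their method is to introduce a parameter and to compare the low spectrum with that of a model operator.

We carry out a program of this kind for a well known family of operators for which positivity at infinity fails. These are the supercharges of Yang--Mills quantum mechanics \cite{dWHN}. They act on $\fg^d$, where $\fg$ is a compact Lie algebra. We treat $d=3,5,9$, that is, $4$, $8$ or $16$ supercharges. The potential vanishes on the cone of commuting $d$-tuples, and the continuous spectrum reaches zero \cite{dWLN}. The problem is to find the $L^2$-kernel.

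For $d=9$ and $\fg=\su(N)$, string duality requires the kernel to be one-dimensional \cite{Wi}, and this is a basic assumption of the matrix formulation of M-theory \cite{BFSS}. For $d=9$ and general $\fg$, Kac and Smilga \cite{KS} predicted that the dimension is the number of distinguished nilpotent orbits. They used a heuristic mass deformation argument of Porrati and Rozenberg \cite{PR}. For $d=3,5$ the kernel was conjectured to vanish, cf.\ \cite{FGHHY}.

For $\su(2)$ the $L^2$-index was computed by Yi \cite{Yi} and by Sethi and Stern \cite{SS1}. The invariance theorems of \cite{SS2,HH} identify the index with the dimension. In higher rank the index has been obtained from matrix integrals together with heuristic formulas for the contribution of infinity \cite{MNS,GG,LY}. Formal asymptotics of zero modes are given in \cite{FGHHY,LiY}. We also have a recollection, which we could not verify, that the case $d=9$, $\fg=\su(N)$ was announced in a 2026 preprint of OpenAI. We claim no priority for that case and use nothing from that work.

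In this paper we prove these predictions for $d=3,5,9$ and every compact semisimple $\fg$ (Theorem~\ref{T:main}). To our knowledge the Kac--Smilga formula for general $\fg$ and the vanishing in higher rank have not been proved before. The remaining model $d=2$, for which see \cite{FH}, is not treated.

The idea of counting ground states by a mass deformation comes from \cite{PR,KS}. For $d=9$ we use the deformation of Berenstein, Maldacena and Nastase \cite{BMN}. Its fluctuation spectrum and the protection of its vacua were found in \cite{DSV1,DSV2}. For $d=3,5$ we use deformations of the kind classified in \cite{KP}. We rederive the algebraic facts that we need. Our contribution is the control of the massless limit, by a gluing formula (Theorem~\ref{T:glue}) which accounts for all states escaping along the singular cone.

\section{The Main Results}

\subsection{The operators}

Fix $d\in\{3,5,9\}$. Let $\gamma^1,\dots,\gamma^d$ be symmetric matrices on $S=\RR^{2(d-1)}$ with $\gamma^i\gamma^j+\gamma^j\gamma^i=2\delta^{ij}$, and write $\gamma(v)=\sum v_i\gamma^i$. They define the complex, quaternionic or octonionic Hopf map, so that
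\begin{equation}\label{E:hopf}
\sum\nolimits_i\la\ve,\gamma^i\ve\ra^2=|\ve|^4,\qquad \ve\in S.
\end{equation}
A product of two or three distinct $\gamma^i$ is skew. In particular $\Gamma=\gamma^1\gamma^2\gamma^3$ is a complex structure. Let $S^+\subset S\otimes\CC$ be its $\ii$-eigenspace.

For a Euclidean space $V$, the exterior algebra $\FF(V)=\bigwedge(S^+\otimes_\RR V)$ is an irreducible graded module over the Clifford algebra of $S\otimes V$. The group $O(V)$ acts on it in the natural way. We write the Clifford generators as self-adjoint operators $\theta(v)$ with $\theta(v)^2=|v|^2$, and extend $\theta$ complex-linearly. For $B\in\so(S\otimes V)$ and an orthonormal basis $e_c$ set
\[
\sigma(B)=\tfrac14\sum\theta(Be_c)\theta(e_c),\qquad\text{so that}\quad[\sigma(B),\theta(v)]=\theta(Bv).
\]

Let $\fg$ be a compact Lie algebra with an invariant inner product. Let $\Aut(\fg)$ be the group of its isometric automorphisms and $G$ the subgroup of inner ones. Our Hilbert space is
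\[
\HH(\fg)=L^2\big(\fg^d,\FF(\fg)\big)^G .
\]
For $X\in\fg^d$ put $F_{ij}=[X_i,X_j]$, $|F|^2=\sum_{i<j}|F_{ij}|^2$ and $p_i=-\ii\,\partial/\partial X_i$. For a unit vector $\ve\in S$ the \emph{supercharge} is
\begin{equation}\label{E:Q}
Q_\ve\ =\ D+\Phi\ =\ \theta\Big(\sum_i\gamma^i\ve\otimes p_i\Big)+\theta\Big(\sum_{i<j}\gamma^i\gamma^j\ve\otimes F_{ij}\Big).
\end{equation}
Here $D^2=-\Delta$, so $Q_\ve$ is essentially self-adjoint on $C_0^\infty$, cf.\ \cite{Ch}. By Lemma~\ref{L:square} below, on invariant sections
\begin{equation}\label{E:H}
Q_\ve^2\ =\ H\ :=\ -\Delta+|F|^2+2\ii\sigma(B_X),\qquad B_X:=\sum\gamma^i\otimes\ad X_i .
\end{equation}
Thus the norm $\|Q_\ve u\|$, the domain and the kernel do not depend on $\ve$, and we often omit $\ve$. We write $Q^{\fg}$ when the algebra must be indicated. Set
\[
K(\fg)=\ker Q\subset\HH(\fg),\qquad K(0)=\CC .
\]
This is also the space of all invariant $L^2$ solutions of $H\psi=0$, because such a solution satisfies $\|Q(\chi\psi)\|=\|\,|d\chi|\psi\|$ for radial cut-off functions $\chi$.

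There are further symmetries. A pair $(\Omega,\hat\Omega)\in\so(d)\oplus\so(S)$ with $[\hat\Omega,\gamma(v)]=\gamma(\Omega v)$ acts on $\HH(\fg)$ by
\begin{equation}\label{E:sym}
-\la\Omega X,\partial\ra+\sigma(\hat\Omega\otimes1).
\end{equation}
The pairs with $\hat\Omega=\frac14\sum\gamma(\Omega e_i)\gamma^i$ generate $\mathrm{Spin}(d)$. For these we denote \eqref{E:sym} by $L_\Omega$. The element $-1\in\mathrm{Spin}(d)$ acts as the grading. All the operators \eqref{E:sym}, together with $\Aut(\fg)$, generate a compact group $\mathcal A$ which permutes the $Q_\ve$.

\subsection{The kernel}

Let $\fg$ be semisimple. Let $\mathcal N(\fg)$ be the finite set of $G$-conjugacy classes of homomorphisms $\su(2)\to\fg$. Let $\mathcal D(\fg)$ be the set of classes whose centralizer in $\fg$ is zero. These sets parametrize the nilpotent and the distinguished nilpotent orbits of $\fg\otimes\CC$, cf.\ \cite{CM}. Our main result is the following.

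\begin{theorem}\label{T:main}
Let $\fg\ne0$ be a compact semisimple Lie algebra.
\begin{enumerate}
\item If $d=9$, then $K(\fg)$ is isomorphic, as a representation of $\Aut(\fg)$, to the permutation representation $\CC[\mathcal D(\fg)]$. Its elements are even and $\mathrm{Spin}(9)$-invariant.
\item If $d=3$ or $d=5$, then $K(\fg)=0$.
\end{enumerate}
\end{theorem}

By the classification of nilpotent orbits \cite{CM}, for $d=9$ the dimension is as follows.
\[
\begin{array}{l|l}
\fg&\dim K(\fg)\\ \hline
\su(N)&1\\
\so(N)&\text{the number of partitions of $N$ into distinct odd parts}\\
\mathfrak{sp}(N)\ \text{(rank $N$)}&\text{the number of partitions of $N$ into distinct parts}\\
\fg_2,\ \mathfrak f_4,\ \mathfrak e_6,\ \mathfrak e_7,\ \mathfrak e_8&2,\ 4,\ 3,\ 6,\ 11
\end{array}
\]

The next estimate takes the place of the Fredholm property.

\begin{theorem}\label{T:poincare}
Let $\fg$ be compact semisimple. Then $\dim K(\fg)<\infty$, and the orthogonal projection $\Pi$ onto $K(\fg)$ satisfies
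\[
\|u-\Pi u\|\ \le\ C\,\|(1+|X|)Qu\|
\]
for all $u\in\HH(\fg)$ for which the right-hand side is finite.
\end{theorem}

\subsection{The gluing formula}

A \emph{Levi subalgebra} $\fl\subset\fg$ is the centralizer of an abelian subalgebra. There are finitely many conjugacy classes $[\fl]$. Write $\fl=\fz\oplus\fs$, where $\fz$ is the center and $\fs$ is semisimple. Let $L\subset G$ be the connected subgroup of $\fl$, let $N(L)$ be its normalizer, and put $W_\fl=N(L)/L$. The \emph{model space} and the \emph{model operator} are
\[
\HH^\mo=\bigoplus_{[\fl]}\Big(L^2\big(\fz^d,\FF(\fz)\big)\otimes K(\fs)\Big)^{W_\fl},\qquad Q_\ve^\mo=\bigoplus_{[\fl]}Q^{\fz}_\ve\otimes1 .
\]
The summand of $\fl=\fg$ is $K(\fg)$. An element of $\HH^\mo$ is the same as a $G$-equivariant family $(f_\fl)$ indexed by all Levi subalgebras, so $\mathcal A$ acts on $\HH^\mo$.

A \emph{mass term} is an operator $M=\theta(\sum\eta_i\otimes X_i)$ with $\eta_i\in S$. The same formula on each $\fz^d$ defines $M^{\fz}$ and $M^\mo$. Given unit vectors $\ve_1,\dots,\ve_k$ and mass terms $M_1,\dots,M_k$, consider on their maximal domains the forms
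\[
\EE_\mu(u)=\frac1k\sum_a\|(Q_{\ve_a}+\mu M_a)u\|^2,\qquad
\EE^\mo(f)=\frac1k\sum_a\|(Q^\mo_{\ve_a}+M_a^\mo)f\|^2 .
\]
Fix a closed subgroup of $\mathcal A$ preserving these forms, and an irreducible representation $\pi$ of it. A subscript $\pi$ denotes the isotypic component.

\begin{theorem}\label{T:glue}
Let $\fg$ be compact semisimple. Assume that for all small $\mu>0$
\begin{equation}\label{E:confine}
\mu^2\|\,|X|u\|^2\ \le\ C\big(\EE_\mu(u)+\mu\|u\|^2\big),\qquad u\in\HH(\fg)_\pi .
\end{equation}
Then for every $n$, the $n$-th min-max value of $\mu^{-1}\EE_\mu$ on $\HH(\fg)_\pi$ converges, as $\mu\to0$, to the $n$-th min-max value of $\EE^\mo$ on $\HH^\mo_\pi$.
\end{theorem}

\subsection{An outline of the proof}

Section~\ref{S:algebra} collects algebraic identities. In Section~\ref{S:model} we construct an approximate intertwining map between $Q^{\fl}$ and $Q^{\fg}$ near a stratum of the cone $F=0$. Its error is controlled on a whole conical neighborhood of the stratum. In Section~\ref{S:gluing} we use it to prove Theorems~\ref{T:poincare} and~\ref{T:glue} by induction on $\fg$.

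In Section~\ref{S:nine} we take $d=9$ and a mass deformation whose kernel is independent of $\mu$. For large $\mu$ the kernel is $\CC[\mathcal N(\fg)]$. For small $\mu$ it is $\bigoplus K(\fs)^{W_\fl}$, by the gluing formula. This determines $K(\fg)$ inductively. Section~\ref{S:low} treats $d=3,5$ in a similar way, with an index in place of the kernel.

\section{Algebraic Preliminaries}\label{S:algebra}

An element $\xi\in\fg$ acts on sections by $\xi\cdot=\la[X,\xi],\partial\ra+\sigma(1\otimes\ad\xi)$. Put $n_i=\la\ve,\gamma^i\ve\ra$ and $X_n=\sum n_iX_i$.

\begin{lemma}\label{L:square}
$Q_\ve^2=H-2\ii\,(\xi\cdot)|_{\xi=X_n}$. For a mass term $M$,
\begin{equation}\label{E:QM}
[Q_\ve,M]_+=\sum_{k,i}\la\gamma^k\ve,\eta_i\ra\big(\la X_i,p_k\ra+\la p_k,X_i\ra\big)
+2\sum_{j<l,\ i}\la\gamma^j\gamma^l\ve,\eta_i\ra\la F_{jl},X_i\ra-\ii\sigma(\mathbf B\otimes1),
\end{equation}
where $\mathbf B=2\sum_k\big((\gamma^k\ve)\eta_k^T-\eta_k(\gamma^k\ve)^T\big)$.
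\end{lemma}

\begin{proof}
For a vector $P$ of scalar operators,
\[
\theta(P)^2=\sum P_c^2+\tfrac12\sum\theta(e_c)\theta(e_{c'})[P_c,P_{c'}].
\]
Polarizing this gives \eqref{E:QM}. Now apply it to \eqref{E:Q}. For $i\neq j$ we have $\la\gamma^k\ve,\gamma^i\gamma^j\ve\ra=\delta^{ki}n_j-\delta^{kj}n_i$. The terms of $\Phi^2$ with four distinct indices cancel by the Jacobi identity. So the first sum is $-\Delta+|F|^2+2\la[X,X_n],p\ra$. With an orthonormal basis $e_A$ of $\fg$, the second sum is
\[
-\ii\sum_{A}\sum_{k\ne j}\theta(\gamma^k\ve\otimes e_A)\,\theta(\gamma^k\gamma^j\ve\otimes[e_A,X_j]).
\]
It depends only on the symmetric parts of the tensors $\sum_{k\ne j}\gamma^k\ve\otimes\gamma^k\gamma^j\ve$. The polarization of \eqref{E:hopf} reads
\[
\sum_k\Big(\la a,\gamma^kb\ra\gamma^k+(\gamma^ka)(\gamma^kb)^T+(\gamma^kb)(\gamma^ka)^T\Big)=\la a,b\ra+ab^T+ba^T .
\]
With $a=\ve$, $b=\gamma^j\ve$ it shows that the symmetric part is $\frac12(n_j-\gamma^j)$. Hence the second sum equals $2\ii\sigma(B_X)-2\ii\sigma(1\otimes\ad X_n)$.
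\end{proof}

The following invariance theorem is due to Sethi and Stern \cite{SS2} and to Hasler and Hoppe \cite{HH}.

\begin{lemma}\label{L:inv}
The group $\mathrm{Spin}(d)$ acts trivially on $K(\fg)$. In particular $K(\fg)$ is even.
\end{lemma}

\begin{proof}
Let $\Omega$ generate the rotation of the $(k,l)$-plane, with $\Omega e_k=e_l$. Let $M_\ve$ be the mass term with
\[
\eta_k=\gamma^l\ve,\qquad\eta_l=-\gamma^k\ve,\qquad\eta_i=b\gamma^i\gamma^k\gamma^l\ve\quad(i\ne k,l),\qquad b=\frac{5-d}{2(d-2)} .
\]
Average \eqref{E:QM} over an orthonormal basis of $\ve$'s. The first term becomes $2\la\Omega X,p\ra$. The second involves traces of products of one, three or five distinct $\gamma$'s. These vanish, except for five factors when $d=5$, and then $b=0$. The average of $\mathbf B$ is $\frac2{d-1}(2-b(d-2))\gamma^k\gamma^l=\gamma^k\gamma^l=-2\hat\Omega$. So the average of $[Q_\ve,M_\ve]_+$ is $2\ii L_\Omega$.

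Let $\psi\in K(\fg)$ be an eigenvector of $L_\Omega$, and let $\chi_R=\chi(|X|/R)$ be a cut-off function. Then $\la\chi_R\psi,[Q_\ve,M_\ve]_+\psi\ra=\la[Q_\ve,\chi_R]\psi,M_\ve\psi\ra$ is bounded by $C\int_{|X|\ge R}|\psi|^2$, which tends to zero. Hence the eigenvalue is zero.
\end{proof}

\subsection{Fermionic ground states}

Let $B\in\so(S\otimes V)$ be invertible and put $I=B|B|^{-1}$. The lowest eigenvalue of $2\ii\sigma(B)$ is $-\frac12\tr|B|$, and it is simple. We call its eigenspace the \emph{ground line} of $B$. A unit vector $\phi$ in it satisfies
\begin{equation}\label{E:ground}
\theta\big((B+\ii|B|)v\big)\phi=0,\qquad\la\phi,\theta(v)\theta(v')\phi\ra=\la v,v'\ra+\ii\la v,Iv'\ra .
\end{equation}
All of this follows by splitting $B$ into $2\times2$ blocks.

\begin{lemma}\label{L:canonical}
Let $B=\sum_{k\le3}\gamma^k\otimes a_k+t\,\Gamma\otimes1$ be invertible, with $a_k\in\so(V)$, $t\in\RR$. Its ground line contains an even unit vector which depends smoothly and $O(V)$-equivariantly on $(a_k,t)$. This section is parallel for the connection induced by $\FF(V)$.
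\end{lemma}

\begin{proof}
We have $S^+=\CC^2\otimes\CC^{(d-1)/2}$, with $\gamma^1,\gamma^2,\gamma^3$ acting on $\CC^2$ as the Pauli matrices. On $S^+\otimes V$ we get $B=\ii A\otimes1$, where $A=t-\ii\sum\gamma^k\otimes a_k$ is a Hermitian operator on $\CC^2\otimes V$. The ground line is $\det(E\otimes\CC^{(d-1)/2})$, where $E$ is the positive spectral subspace of $A$.

The operator $A$ commutes with the quaternionic structure of $\CC^2\otimes V$. So $E$ is quaternionic, has even complex dimension, and carries a canonical unit volume element. The volume element is preserved by quaternionic isometries, and therefore by $O(V)$ and by parallel transport. It remains to fix a volume element of $\CC^{(d-1)/2}$.
\end{proof}

\section{The Model Operator Near a Stratum}\label{S:model}

From now on $\fg$ is semisimple. The unitary dilation which replaces $X$ by $sX$ turns $sQ$ into
\[
Q_h\ :=\ D+h^{-1}\Phi,\qquad h=s^{-3},
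\]
and it turns $s(Q+\mu M)$ into $Q_h+\mu s^2M$. On invariant sections
\begin{equation}\label{E:Hh}
Q_h^2=-\Delta+h^{-2}|F|^2+2\ii h^{-1}\sigma(B_X).
\end{equation}
We study the limit $h\to0$.

\subsection{The slice}

Fix a Levi subalgebra $\fl=\fz\oplus\fs$ and put $\fm=\fl^\perp$. Let $Z=Z_\fl\subset\fz^d$ be the set of tuples whose centralizer is $\fl$. Its complement is a finite union of subspaces of codimension $d$. Commuting elements of $\fg$ lie in a common Cartan subalgebra, so
\begin{equation}\label{E:strata}
\{F=0\}=\bigsqcup\nolimits_{[\fl]}G\cdot Z_\fl .
\end{equation}
Write $x=z+y\in\fl^d$, with $z\in\fz^d$, $y\in\fs^d$. We keep $z$ in a compact $W_\fl$-invariant set $Z_0\subset Z$ and take $y$ small. Constants may depend on $Z_0$. Put
\[
a_i=\ad x_i|_\fm,\qquad\Lambda_x=-\sum a_i^2>0,\qquad N_x=\Big\{w\in\fm^d:\sum a_iw_i=0\Big\}=[x,\fm]^\perp .
\]
Let $P_x$ be the orthogonal projection of $\fm^d$ onto $N_x$. In this section $B_x$ is restricted to $S\otimes\fm$, where it is invertible. Define
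\[
\Sigma_\delta=\{x+w:\ z\in Z_0,\ w\in N_x,\ |y|^2+|w|^2\le\delta^2\},\qquad T_\delta=G\cdot\Sigma_\delta .
\]
The map $G\times_{N(L)}\Sigma_\delta\to\fg^d$ is injective on $G\times_{N(L)}Z_0$ and has invertible differential there. So it is an embedding for small $\delta$. Fix such a $\delta_0$ and put $\Sigma=\Sigma_{\delta_0}$.

Invariant sections on $T_{\delta_0}$ are the same as $N(L)$-equivariant sections on $\Sigma$. Their $L^2$-norm is computed with a measure $\varrho(x,w)\,dx\,dw$, where $\varrho$ is smooth and positive and $\varrho(x,0)=\mathrm{const}\cdot(\det\Lambda_x)^{1/2}$.

\subsection{The transverse ground state}

The space $\fm$ is a sum of root planes. On such a plane $\ad z_i=\alpha(z_i)\iota$, where $\iota$ is a fixed complex structure. So on this plane
\[
I_z:=B_z|B_z|^{-1}=\gamma\big(\alpha(z)/|\alpha(z)|\big)\otimes\iota .
\]
The ground lines of $B_z$ form a line bundle over $Z$. Its curvature is a multiple of $\tr(I_z\,dI_z\wedge dI_z)$, which vanishes since $\tr\iota=0$. The set $Z$ is simply connected and $Z\cap\fz^3$ is connected. Hence the section given over $Z\cap\fz^3$ by Lemma~\ref{L:canonical} extends uniquely to a parallel section $\phi_z$ over $Z$.

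This section is even. By uniqueness it is equivariant under the automorphisms of $\fg$ which preserve $\fl$. The symmetries \eqref{E:sym} annihilate it, because by \eqref{E:ground} the number $\la\phi_z,\sigma(\hat\Omega\otimes1)\phi_z\ra$ is a multiple of $\tr(I_z(\hat\Omega\otimes1))=0$.

Let $\phi_x$ be the normalized projection of $\phi_z$ to the ground line of $B_x$. For $\omega\in\fm^d$ put
\[
\varphi_x(\omega)=c(x)\exp\Big(-\tfrac12\la P_x\omega,\Lambda_x^{1/2}P_x\omega\ra\Big)\,\phi_x ,
\]
with $c(x)>0$ chosen so that $\int_{N_x}|\varphi_x|^2=\varrho(x,0)^{-1}$. We view $\varphi_x(\omega)$ as a map $\FF(\fl)\to\FF(\fm)\otimes\FF(\fl)=\FF(\fg)$. It commutes with the Clifford generators of $\fl$.

Since $\tr(\Lambda_z^{1/2}|_{N_z})=(d-1)\tr_\fm\Lambda_z^{1/2}=\frac12\tr|B_z|$, the oscillator
\[
H_z^\perp=-\Delta_\omega+\la\omega,\Lambda_z\omega\ra+2\ii\sigma(B_z)\qquad\text{on }L^2\big(N_z,\FF(\fg)\big)
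\]
is non-negative. Its kernel is $\varphi_z\FF(\fl)$, and its spectral gap is uniform on $Z_0$.

For an $N(L)$-equivariant section $v$ on $\fl^d$, define the invariant section $Jv$ by
\[
(Jv)(x+w)=h^{-\frac14\dim N_x}\,\beta(|w|/h^{1/4})\,\varphi_x(h^{-1/2}w)\,v(x),\qquad x+w\in\Sigma .
\]
Here and below $\beta:[0,\infty)\to[0,1]$ is smooth, equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. The map $J$ commutes with all the symmetries, and $J^*J=1+O(h^{1/2})$. If $\fl=\fg$, then $J$ is the identity.

\begin{proposition}\label{P:BO}
Let $h\to0$ and $\delta\to0$ along a sequence.
\begin{enumerate}
\item Let $u\in\HH(\fg)$ be supported in $T_\delta$, with $\|u\|$ bounded and $h\|Q_hu\|^2\to0$. Then, for every $\ve$,
\[
\|u-JJ^*u\|\to0,\qquad\|Q_h^{\fl}J^*u-J^*Q_hu\|\to0 .
\]
\item Let $v$ be equivariant and supported in $\{z\in Z_0,\ |y|\le\delta\}$, with $\|v\|+\|Q_h^{\fl}v\|$ bounded. Then there is $u\in\HH(\fg)$, linear in $v$ and supported in $T_{\delta+h^{1/4}}$, such that, for every $\ve$,
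\[
\|u-Jv\|\to0,\qquad\|Q_hu-JQ_h^{\fl}v\|\to0 .
\]
\end{enumerate}
\end{proposition}

The proof takes up the remainder of the section.

\subsection{The operator on the slice}

For $Y\in\fg^d$ write $Y^\ve=\sum\gamma^i\ve\otimes Y_i$. In the linear coordinates $X=x+h^{1/2}\omega$ on $\fl^d\oplus\fm^d$ we have
\begin{gather*}
Q_h=Q_h^{\fl}+h^{-1/2}q_x+r,\\
q_x=\theta\Big(p_\omega^\ve+\sum_{i\ne j}\gamma^i\gamma^j\ve\otimes a_i\omega_j\Big),\qquad
r=\theta\Big(\sum_{i<j}\gamma^i\gamma^j\ve\otimes[\omega_i,\omega_j]\Big).
\end{gather*}
An element $\xi\in\fm$ acts by
\begin{equation}\label{E:gauss}
h^{-1/2}\la[x,\xi],\partial_\omega\ra+g(\xi)+h^{1/2}\la[\omega,\xi]_\fl,\partial_x\ra,\qquad
g(\xi):=\la[\omega,\xi]_\fm,\partial_\omega\ra+\sigma(1\otimes\ad\xi).
\end{equation}

Let $e_A$ be an orthonormal basis of $\fm$. At $X\in\Sigma$ let $\nu_A$ be the normal vectors to $\Sigma$ determined by $\la\nu_A,[X,e_B]\ra=\delta_{AB}$. Then $\nu_A=[x,\Lambda_x^{-1}e_A]+O(|w|)$. Suppose an invariant section $u$ agrees on $\Sigma$ with a smooth section $\psi$. On $\Sigma$ the gradient of $u-\psi$ is $-\sum\nu_A\,(e_A\cdot\psi)$. Therefore
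\begin{equation}\label{E:slice}
Q_hu=Q_h\psi+\ii\sum\nolimits_A\theta(\nu_A^\ve)\,(e_A\cdot\psi)\qquad\text{on }\Sigma .
\end{equation}
If $\psi$ depends only on $x$ and $P_x\omega$, the first term of \eqref{E:gauss} drops out.

Take $\psi=\varphi_xv$. Apart from $\varphi_xQ_h^{\fl}v$, the terms of \eqref{E:slice} of orders $h^{-1/2}$ and $h^0$ are $h^{-1/2}(q_x\varphi_x)v$ and $R_xv$, where
\begin{equation}\label{E:R}
R_x=\theta(p_x^\ve)\varphi_x+r\varphi_x+\ii\sum\nolimits_A\theta\big([x,\Lambda_x^{-1}e_A]^\ve\big)\,g(e_A)\varphi_x .
\end{equation}
The next lemma is the key point. It bounds the leading term by the commutators of $x$, rather than by the distance of $x$ from the stratum.

\begin{lemma}\label{L:key}
$|q_x\varphi_x(\omega)|\le C|F(x)|\,e^{-c|\omega|^2}$ for $\omega\in N_x$.
\end{lemma}

\begin{proof}
Since $\sum a_i\omega_i=0$, we have
\[
q_x\varphi_x=\theta\Big(\ii(P_x\Lambda_x^{1/2}\omega)^\ve+B_x\omega^\ve\Big)\varphi_x .
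\]
The commutators $[a_i,a_j]$ are $O(|F(x)|)$. So are $|B_x|^2-1\otimes\Lambda_x$ and $[a_i,\Lambda_x]$. The square root is smooth on positive definite matrices, so the same holds for $|B_x|-1\otimes\Lambda_x^{1/2}$ and $[a_i,\Lambda_x^{1/2}]$. The last bound gives $(1-P_x)\Lambda_x^{1/2}\omega=O(|F(x)||\omega|)$. Thus the argument of $\theta$ is $(B_x+\ii|B_x|)\omega^\ve+O(|F(x)||\omega|)$, and \eqref{E:ground} applies.
\end{proof}

\begin{lemma}\label{L:corrector}
There is a smooth $N(L)$-equivariant family of maps $\varphi'_z(\omega):\FF(\fl)\to\FF(\fg)$, each a polynomial in $\omega\in N_z$ times $|\varphi_z(\omega)|$, such that $q_z\varphi_z'+R_z=0$ on $N_z$.
\end{lemma}

Here functions on $N_z$ are extended to $\fm^d$ by composing with $P_z$. The operator $q_z$ preserves this class of functions.

\begin{proof}
We first show that $R_z$ is orthogonal to $\ker H_z^\perp$. We pair each term of \eqref{E:R} with $\varphi_z/\|\varphi_z\|^2$ in $L^2(N_z,\FF(\fm))$, which gives an endomorphism of $\FF(\fl)$.

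\emph{The first term.} The covector $\la\varphi_z,\partial_x\varphi_x|_{x=z}\ra$ is $L$-invariant, so it vanishes on $\fs^d$. Along $\fz^d$ the section $\phi_z$ is parallel and the Gaussian is real. Moreover, replacing $N_z$ by $N_{z'}$ changes the norm of $\varphi_{z'}$ only by $O(|z'-z|^2)$. Hence the pairing is
\[
-\ii\,\theta\big((\partial_x\log\|\varphi_x\|)^\ve\big)=\tfrac\ii2\,\theta\big((\partial_x\log\varrho)^\ve\big).
\]

\emph{The second term.} The Gaussian covariance of $\omega_i$ and $\omega_j$ is $\frac12(\delta_{ij}+a_ia_j\Lambda_z^{-1})\Lambda_z^{-1/2}$. This is a symmetric operator on $\fm$. So $[\omega_i,\omega_j]$ has mean zero, and the pairing vanishes.

\emph{The third term.} Only the part of $g(e_A)$ which is odd on $\FF(\fm)$ contributes. With orthonormal bases $s_b$ of $S$ and $e_a$ of $\fl$, this part is $\frac12\sum\theta(s_b\otimes[e_A,e_a])\theta(s_b\otimes e_a)$. Note that $[z,\Lambda_z^{-1}e_A]^\ve=B_z(\ve\otimes\Lambda_z^{-1}e_A)$. By \eqref{E:ground},
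\begin{multline*}
\sum_A\big\la\phi_z,\theta([z,\Lambda_z^{-1}e_A]^\ve)\,\theta(s_b\otimes[e_A,e_a])\phi_z\big\ra\\
=\sum_i\la\gamma^i\ve,s_b\ra\tr_\fm(\Lambda_z^{-1}a_i\ad e_a)-\ii\la\ve,s_b\ra\tr_\fm(\Lambda_z^{-1/2}\ad e_a).
\end{multline*}
The last trace is zero, being that of a symmetric times a skew operator. The first trace is minus the derivative of $\frac12\log\det\Lambda_x$ with respect to the $e_a$-component of $x_i$. So the pairing is $-\frac\ii2\theta((\partial_x\log\varrho)^\ve)$, which cancels the first term.

Since the $\ad z_i$ commute, the computation in Lemma~\ref{L:square} applies to $q_z$. On functions of $P_z\omega$ it gives
\[
q_z^2=H_z^\perp-2\ii\,(z_n\cdot),\qquad z_n=\sum n_iz_i\in\fz .
\]
The map $R_z$ is $L$-equivariant and $\fz$ acts trivially on $\FF(\fl)$. So the range of $R_z$ consists of $\fz$-invariant functions, on which $q_z^2=H_z^\perp$. Put $\varphi'_z=-q_z(H_z^\perp)^{-1}R_z$. This has the stated form and is smooth in $z$, because $H_z^\perp$ preserves the finite-dimensional space of polynomials of degree at most two times the Gaussian.
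\end{proof}

Put $\varphi'_x(\omega)=\varphi'_z(P_x\omega)$, and define $J'$ like $J$, with $\varphi'_x$ in place of $\varphi_x$. Define $E$ by
\begin{equation}\label{E:intertwine}
Q_h(J+h^{1/2}J')v=JQ_h^{\fl}v+Ev .
\end{equation}

\begin{lemma}\label{L:error}
On $\Sigma$ we have $Ev=h^{-\frac14\dim N_x}\big(E_0v+h^{1/2}E_1\partial_xv\big)$, where
\[
|E_0(x,\omega)|\le C\big(|y|+h^{1/2}+h^{-1/2}|F(x)|\big)e^{-c|\omega|^2},
\]
and $E_1(x,\omega)$ and its first derivatives are bounded by $Ce^{-c|\omega|^2}$.
\end{lemma}

\begin{proof}
Insert $\psi=(\varphi_x+h^{1/2}\varphi'_x)v$ in \eqref{E:slice}. The term $h^{-1/2}q_x\varphi_x$ is estimated by Lemma~\ref{L:key}. The term $q_x\varphi'_x+R_x$ vanishes at $y=0$ by Lemma~\ref{L:corrector}, so it is $O(|y|)$. The term $h^{1/2}Q_h^{\fl}(\varphi'_xv)$ has the stated form, since $Q_h^{\fl}=D+h^{-1}\Phi(x)$. Each remaining term is $h^{1/2}$ times a bounded multiple of $v$ or $\partial_xv$. All coefficients have Gaussian decay, and the cut-off in $J$ and $J'$ contributes $O(h^\infty)$.
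\end{proof}

\subsection{Proof of Proposition \ref{P:BO}}

(1) Identify $N_x$ isometrically with $N_z$, smoothly in $x$. Let $\partial_x$ denote the horizontal derivative on the bundle $N$ for a metric connection. The $\fl$-component of $F_{ij}(x+w)$ is $F_{ij}(x)+O(|w|^2)$, and its $\fm$-component is $a_iw_j-a_jw_i+O(|w|^2)$. Hence on $\Sigma_\delta$
\begin{equation}\label{E:Flower}
|F(x+w)|^2\ \ge\ \tfrac12|F(x)|^2+(1-C\delta)\la w,\Lambda_zw\ra .
\end{equation}
Also $|\nabla u|^2\ge(1-C\delta)(|\partial_xu|^2+|\partial_wu|^2)$. The quantities $\varrho$ and $\sigma(B_X)$ differ from their values at $z$ by $O(\delta)$. Multiply \eqref{E:Hh} by $h$ and use the spectral gap of $H_z^\perp$ in each fiber. This gives
\begin{equation}\label{E:apriori}
h\|\partial_xu\|^2+h^{-1}\|\,|F(x)|u\|^2+\|u-JJ^*u\|^2\ \le\ Ch\|Q_hu\|^2+o(1)\|u\|^2\ \longrightarrow\ 0 .
\end{equation}
The adjoint of \eqref{E:intertwine} is $(J+h^{1/2}J')^*Q_hu=Q_h^{\fl}J^*u+E^*u$. By Lemma~\ref{L:error} and one integration by parts,
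\[
\|E^*u\|\le C\big((\delta+h^{1/2})\|u\|+h^{1/2}\|\partial_xu\|+h^{-1/2}\|\,|F(x)|u\|\big).
\]
This tends to zero by \eqref{E:apriori}, and so does $h^{1/2}\|J'^*Q_hu\|$.

(2) In \eqref{E:Hh} for $\fl$ the last term is $O(|y|/h)$. So $h\|\partial_xv\|^2+h^{-1}\|\,|F(x)|v\|^2\to0$, and therefore $Ev\to0$ for every $\ve$. The corrector depends on $\ve$, so we write it as $\varphi'_{z,\ve}$. Fix $\ve_0$ and put $u=(J+h^{1/2}J'_{\ve_0})v$. For $\ve_0$ the claim follows from \eqref{E:intertwine}.

For another $\ve$, the proof of Lemma~\ref{L:error} shows that $Q_hu-JQ_h^{\fl}v$ is, up to $o(1)$, the section defined by $q_z(\varphi'_{z,\ve_0}-\varphi'_{z,\ve})v$. This section is asymptotically orthogonal to the range of $J$, because $q_z$ is symmetric and annihilates $\varphi_z$. But $\|Q_hu\|$ and $\|Q_h^{\fl}v\|$ do not depend on $\ve$, and they differ by $o(1)$. So this section tends to zero. \hfill$\square$

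\section{The Gluing Formula}\label{S:gluing}

Let $\Pi_h$ be the orthogonal projection onto $\ker Q_h^{\fs}$. We identify this kernel with $K(\fs)$ by dilation. Theorem~\ref{T:poincare} for $\fs$ then reads
\begin{equation}\label{E:Ph}
\|v-\Pi_hv\|\le C\|(h^{1/3}+|y|)Q_h^{\fs}v\| .
\end{equation}

\begin{proposition}\label{P:profile}
Assume Theorem~\ref{T:poincare} for the semisimple part of each proper Levi subalgebra. Let $h=h_j\to0$, and let $u_j\in\HH(\fg)$ have $\|(1+|X|)u_j\|+\|Q_hu_j\|$ bounded. Assume either that Theorem~\ref{T:poincare} holds for $\fg$, or that all $u_j$ vanish on a fixed neighborhood of $0$.

Then a subsequence has a \emph{profile} $f=(f_\fl)\in\HH^\mo$, with each $f_\fl\in H^1(\fz^d)$, such that for every bounded continuous invariant function $b\ge0$, every $\ve$ and every mass term $M$,
\begin{gather}
\sum_{[\fl]}\int b|f_\fl|^2=\lim\int b|u_j|^2,\label{E:mass}\\
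\sum_{[\fl]}\int b\,|(Q^{\fz}+M^{\fz})f_\fl|^2\le\liminf\int b\,|(Q_h+M)u_j|^2 .\label{E:lsc}
\end{gather}
For finitely many such sequences, the profiles depend on them linearly and $\mathcal A$-equivariantly.
\end{proposition}

\begin{proof}
Pass to a subsequence along which the measures $|u_j|^2dX$ converge to a measure $\nu$. No mass is lost at infinity. By \eqref{E:Hh}, $\nu$ is carried by $\{F=0\}$. We treat the strata \eqref{E:strata} by induction on $\dim\fl$. For each one we construct $f_\fl\in H^1$ such that, on invariant functions, the restriction of $\nu$ to $G\cdot Z_\fl$ is $|f_\fl|^2dz$.

\emph{Step 1: cutting off the other strata.} Let $\chi\in C_0^\infty(Z_\fl)$ be $W_\fl$-invariant. Put $t=(|y|^2+|w|^2)^{1/2}$ and $\beta_\delta=\beta(t/\delta)$, and view $\chi(z)\beta_\delta$ as an invariant function on $\fg^d$. We claim that
\begin{equation}\label{E:annulus}
\lim_{\delta\to0}\ \limsup_{j\to\infty}\ \|\chi\,|d\beta_\delta|\,u_j\|=0 .
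\end{equation}
The square of the upper limit is at most $C\delta^{-2}\nu(A_\delta)$, where $A_\delta=\{z\in\operatorname{supp}\chi,\ \delta/2\le t\le\delta\}$.

By \eqref{E:Flower}, a commuting tuple in $A_\delta$ is conjugate to some $x=z+y$ with $0<|y|\le\delta$. Its centralizer $\fl'$ is strictly contained in $\fl$. The center $\fz'$ of $\fl'$ contains $\fz$, and $z\in\fz'^d\setminus Z_{\fl'}$. So $x$ is within distance $\delta$ of the singular set $\fz'^d\setminus Z_{\fl'}$. That set is a finite union of subspaces of codimension $d\ge3$. By Hardy's inequality, $f_{\fl'}\in H^1$ divided by the distance to it lies in $L^2$. Hence $\nu(A_\delta)=o(\delta^2)$, which proves \eqref{E:annulus}.

By a diagonal argument we can choose $\delta_j\to0$ so slowly that, with $\beta_j=\beta_{\delta_j}$ and for all $\chi$,
\begin{equation}\label{E:slow}
\|\chi|d\beta_j|u_j\|\to0,\qquad\|\chi\beta_ju_j\|^2\to\int_{G\cdot Z_\fl}\chi^2d\nu .
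\end{equation}

\emph{Step 2: strong convergence.} Proposition~\ref{P:BO}(1) applies to $\chi\beta_ju_j$. For $v_j=J^*(\chi\beta_ju_j)$ it shows that
\[
\|Q_h^{\fl}v_j\|^2=\|\partial_zv_j\|^2+\|Q_h^{\fs}v_j\|^2
\]
is bounded. As $v_j$ is supported in $|y|\le\delta_j$, \eqref{E:Ph} gives $v_j-\Pi_hv_j\to0$. The functions $\Pi_hv_j$ of $z$ are bounded in $H^1$ and take values in the finite-dimensional space $\FF(\fz)\otimes K(\fs)$. So a subsequence of $\Pi_hJ^*(\beta_ju_j)$ converges in $L^2_{\rm loc}(Z_\fl)$. Call the limit $f_\fl$. Then $\|\chi\beta_ju_j\|\to\|\chi f_\fl\|$, and \eqref{E:slow} identifies $\nu$ on the stratum. If $\fl=\fg$ and the $u_j$ vanish near $0$, we have $f_\fg=0$ without using \eqref{E:Ph}.

\emph{Step 3: the limit equation.} Along any further subsequence we may assume that the measures $|(Q_h+M)u_j|^2dX$ converge vaguely to a measure $\nu'$, and that $\Pi_hJ^*(\beta_j(Q_h+M)u_j)$ converges weakly in $L^2_{\rm loc}(Z_\fl)$ to some $g_\fl$. Then $|g_\fl|^2dz$ is bounded by the restriction of $\nu'$ to the stratum.

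We have $\Pi_hQ_h^{\fl}=Q^{\fz}\Pi_h$, and $M=M^{\fz}+O(\delta)$ on $\Sigma_\delta$. So Proposition~\ref{P:BO}(1) and \eqref{E:slow} give $(Q^{\fz}+M^{\fz})f_\fl=g_\fl$ on each open set where $\chi=1$. Thus this equation holds on $Z_\fl$.

It extends to all of $\fz^d$. Indeed, $f_\fl$ and $g_\fl$ are in $L^2$, and a cut-off at distance $\delta$ from the singular set has gradient $O(\delta^{d/2-1})$ in $L^2_{\rm loc}$. Taking $M=0$ we get $Q^{\fz}f_\fl\in L^2$, so $f_\fl\in H^1$. This completes the induction.

Summing over the strata gives \eqref{E:mass} and \eqref{E:lsc}. Finitely many sequences can be treated with common $\delta_j$, and the maps $\Pi_hJ^*\beta_j$ are linear and equivariant.
\end{proof}

\subsection{Proof of Theorem \ref{T:poincare}}

We use induction on $\dim\fg$. We need two elementary facts. The first is the IMS localization formula. If $\sum\chi_n^2=1$ and $P$ differs from $D$ by a bundle map, then pointwise
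\begin{equation}\label{E:IMS}
\sum|P(\chi_nu)|^2=|Pu|^2+\sum|d\chi_n|^2|u|^2 .
\end{equation}
The second is that, for $\fz\neq0$ and compactly supported $f\in H^1(\fz^d)$,
\begin{equation}\label{E:flat}
\|f\|\le2\|\,|z|Q^{\fz}f\| .
\end{equation}
Indeed, since $\dim\fz^d\ge3$, Hardy's inequality gives $|\la f,Q^{\fz}g\ra|\le2\|\,|z|Q^{\fz}f\|\,\|Q^{\fz}g\|$ for $g\in C_0^\infty$. The sections $Q^{\fz}g$ are dense in $L^2$.

Fix $\ell>1$. We claim that for all large $s$, every invariant $u$ supported in $e^{-\ell}s\le|X|\le e^\ell s$ satisfies $\|\,|X|Qu\|\ge\frac14\|u\|$. If not, dilation produces $h_j\to0$ and unit vectors $u_j$, supported in a fixed annulus, with $\|\,|X|Q_hu_j\|\le\frac14$. By Proposition~\ref{P:profile} their profile has $f_\fg=0$, $\|f\|=1$ and $\|\,|z|Q^\mo f\|\le\frac14$. This contradicts \eqref{E:flat}.

Apply \eqref{E:IMS} with $\chi_n=\chi(\ell^{-1}\log|X|-n)$, for which $|X|^2\sum|d\chi_n|^2\le C\ell^{-2}$. For large $\ell$ we get $\|\,|X|Qu\|\ge\frac18\|u\|$ for all $u\in\HH(\fg)$ vanishing on a sufficiently large ball. Hence, for some $R$,
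\[
\|u\|\le C\big(\|\,|X|Qu\|+\|u\|_{L^2(|X|\le R)}\big).
\]
By elliptic regularity and Rellich's lemma, every $L^2$-bounded sequence with $\|(1+|X|)Qu_j\|\to0$ therefore has a subsequence converging in $L^2$. Its limit lies in $K(\fg)$. Both assertions follow. \hfill$\square$

\subsection{Proof of Theorem \ref{T:glue}}

Dilate by $s=\mu^{-1/2}$. Then $\mu^{-1}\EE_\mu(u)$ becomes the average of $\|(Q_{\ve_a,h}+M_a)u\|^2$, with $h=\mu^{3/2}$.

\emph{Estimate from below.} Take $n$-dimensional subspaces of $\HH(\fg)_\pi$ on which this form is at most $\lambda\|u\|^2$, for a sequence $\mu\to0$. By \eqref{E:confine}, $\|\,|X|u\|$ and $\|Q_hu\|$ are bounded on their unit balls. Apply Proposition~\ref{P:profile} to orthonormal bases. By \eqref{E:mass} the profiles span an $n$-dimensional subspace of $\HH_\pi^\mo$. By \eqref{E:lsc}, $\EE^\mo(f)\le\lambda\|f\|^2$ on it.

\emph{Estimate from above.} The families with $f_\fl\in C_0^\infty(Z_\fl)$ are dense in the domain of $\EE^\mo$. To see this, cut off at infinity and use that subspaces of codimension at least three have zero $H^1$-capacity.

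For such a family put $v_\fl=\beta(|y|/\delta)f_\fl$, viewing $f_\fl$ as a section with values in $\ker Q_h^{\fs}$. If $\delta\to0$ slowly enough, then $v_\fl-f_\fl\to0$ and $Q_h^{\fs}v_\fl\to0$. Proposition~\ref{P:BO}(2) yields $u_\fl$ with
\[
\|u_\fl\|\to\|f_\fl\|,\qquad\|(Q_{\ve_a,h}+M_a)u_\fl\|\to\|(Q^{\fz}_{\ve_a}+M_a^{\fz})f_\fl\| .
\]
For different $[\fl]$ the supports are eventually disjoint. So the linear map $f\mapsto\sum u_\fl$ asymptotically preserves the norm and the form. It is asymptotically equivariant in $L^2$. Projection onto the $\pi$-component does not increase $\EE_\mu$, and the required bound follows. \hfill$\square$

\section{Proof of Theorem \ref{T:main} for $d=9$}\label{S:nine}

\subsection{The deformation}

Put $m_i=2$ for $i\le3$ and $m_i=-1$ for $i\ge4$. Following \cite{BMN}, let $M_\ve$ be the mass term with $\eta_i=m_i\gamma^i\Gamma\ve$, and set $Q_\ve^\mu=Q_\ve+\mu M_\ve$. Put $\kappa(X)=\la[X_1,X_2],X_3\ra$ and
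\begin{align*}
V_\mu&=|F|^2+12\mu\kappa+\mu^2\sum m_i^2|X_i|^2\\
&=\sum_{\text{cyclic}}|F_{12}+2\mu X_3|^2+\sum_{i<j,\ j\ge4}|F_{ij}|^2+\mu^2\sum_{i\ge4}|X_i|^2,\\
H_\mu&=-\Delta+V_\mu+2\ii\sigma\big(B_X+\tfrac32\mu\,\Gamma\otimes1\big).
\end{align*}
The operator $H_\mu$ commutes with $\Aut(\fg)$ and with $\mathrm{Spin}(3)\times\mathrm{Spin}(6)$.

\begin{lemma}\label{L:BMN}
The matrix $(\Omega_\ve)_{ki}=m_i\la\ve,\gamma^k\gamma^i\Gamma\ve\ra$ lies in $\so(3)\oplus\so(6)$, and on invariant sections
\[
(Q_\ve^\mu)^2=H_\mu+2\ii\mu L_{\Omega_\ve}.
\]
\end{lemma}

\begin{proof}
Let $C$ be a product of two or three distinct $\gamma$'s. Then $\la\ve,C\Gamma\ve\ra=0$ unless $C$ commutes with $\Gamma$, that is, unless an even number of its indices are $\ge4$. This gives the first claim, and the first term of \eqref{E:QM} is $2\la\Omega_\ve X,p\ra$.

The second term is $-2\sum_{i<j<l}(m_i+m_j+m_l)\la\ve,\gamma^i\gamma^j\gamma^l\Gamma\ve\ra\la F_{ij},X_l\ra$. If exactly two indices are $\ge4$, then $m_i+m_j+m_l=0$. So only the triple $(1,2,3)$ contributes, and it gives $12\kappa$.

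The matrices $C$ form an orthogonal basis of $\so(S)$, and $\tr(C^T\mathbf B)=4\la\ve,\sum_km_k\gamma^kC\gamma^k\,\Gamma\ve\ra$. Since $\sum m_k=0$, the sum $\sum_km_k\gamma^kC\gamma^k$ equals $-2(m_i+m_j)C$ for two indices and $2(m_i+m_j+m_l)C$ for three. Hence $\mathbf B=-2\hat\Omega_\ve-3\Gamma$. Finally $M_\ve^2=\sum m_i^2|X_i|^2$.
\end{proof}

The sum of the $\Omega_{\ve_a}$ over an orthonormal basis $\ve_1,\dots,\ve_{16}$ is zero. So the form of $H_\mu$ is the form $\EE_\mu$ of Theorem~\ref{T:glue}, with $M_a=M_{\ve_a}$.

We need an estimate for the cubic term. We have $|\nabla\kappa|\le|F|$. By the \L ojasiewicz gradient inequality, $|\kappa|^\vartheta\le C|\nabla\kappa|$ near any zero of $\kappa$, for some $\vartheta<1$. By compactness of the sphere and homogeneity, for every $\eta>0$ there is $C_\eta$ with
\begin{equation}\label{E:cubic}
|\kappa|\le\eta|X||F|+C_\eta|F|^2/|X| .
\end{equation}
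So $V_\mu$ is comparable to $|F|^2+\mu^2|X|^2$ for $|X|\ge C\mu$. It follows that for $\mu>0$ the operator $H_\mu$ has compact resolvent and a form domain independent of $\mu$. Its eigenvalues are continuous in $\mu$, and its eigenfunctions are of Schwartz class.

\begin{lemma}[cf.\ \cite{DSV2}]\label{L:gap}
The spectrum of $H_\mu$ on $\HH(\fg)$ is contained in $\{0\}\cup[\mu,\infty)$.
\end{lemma}

\begin{proof}
Let $j_0,\dots,j_3$ be $\gamma^1\gamma^2,\gamma^4\gamma^5,\gamma^6\gamma^7,\gamma^8\gamma^9$. Let $\Omega_l$ be the rotation with $\hat\Omega_l=j_l/2$. These span a Cartan subalgebra of $\so(3)\oplus\so(6)$. We say that a vector has weight $k\in\mathbb Z^4$ if $-2\ii L_{\Omega_l}$ acts on it by $k_l$.

The matrices $\Gamma j_l$ are commuting symmetric involutions. So there are unit vectors $\ve$ with $j_l\ve=s_l\Gamma\ve$, $s_l=\pm1$. Multiplying $\ve$ by $\gamma^1\gamma^3$, $\gamma^4\gamma^6$ or $\gamma^4\gamma^8$, we can reverse $s_0$, or any two of $s_1,s_2,s_3$. The torus moves $\ve$ along the circle $e^{t\Gamma}\ve$, on which $\Omega_\ve$ is constant. So $\Omega_\ve$ lies in the Cartan subalgebra, and $\Omega_\ve=-2s_0\Omega_0+\sum_{l\ge1}s_l\Omega_l$. Thus on vectors of weight $k$
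\begin{equation}\label{E:BPS}
0\ \le\ (Q_\ve^\mu)^2=H_\mu-\mu\,(-2s_0k_0+s_1k_1+s_2k_2+s_3k_3).
\end{equation}
The four available values of $s_1k_1+s_2k_2+s_3k_3$ are integers with sum zero. They all vanish only if $k_1=k_2=k_3=0$. Hence $H_\mu\ge\mu$ on non-zero weights, and $H_\mu\ge3\mu$ on weights with all $k_l=\pm1$.

Suppose $H_\mu u=\lambda u$ with $u\neq0$ and $0<\lambda<\mu$. Then $u$ has weight zero and $(Q_\ve^\mu)^2u=\lambda u$. So $Q_\ve^\mu u$ is a non-zero eigenvector of $(Q_\ve^\mu)^2$ with eigenvalue $\lambda$. It is a sum of vectors of weights $\pm s$. By \eqref{E:BPS}, $H_\mu$ acts on them by $\lambda\pm\mu<3\mu$, a contradiction.
\end{proof}

By Lemma~\ref{L:gap} and continuity, the isomorphism class of the representation $\mathcal V=\ker H_\mu$ of $\Aut(\fg)$ does not depend on $\mu$. We compute it in the two limits. The frequencies in the next proof were found for $\su(N)$ in \cite{DSV1}.

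\begin{lemma}\label{L:large}
$\mathcal V\cong\CC[\mathcal N(\fg)]$.
\end{lemma}

\begin{proof}
Dilation by $s=\mu$ turns $\mu^{-1}H_\mu$ into
\[
-\hbar\Delta+\hbar^{-1}V_1+2\ii\sigma(B_X+\tfrac32\Gamma\otimes1),\qquad\hbar=\mu^{-3}.
\]
The zeros of $V_1$ are the tuples with $X_i=0$ for $i\ge4$ and $[X_1,X_2]=-2X_3$ cyclically. They form one $G$-orbit for each element of $\mathcal N(\fg)$.

At a zero, $\ad X_k=2\ii\mathsf L_k$ for $k\le3$, where $\mathsf L$ is an angular momentum. Consider an irreducible summand of $\fg\otimes\CC$ of dimension $n$. By addition of angular momenta it contributes the following frequencies.
\begin{itemize}
\item The variables $X_4,\dots,X_9$ give $(4\mathsf L^2+1)^{1/2}=n$, with multiplicity $6n$.
\item The linearization of $F_{12}+2X_3$ and its cyclic permutations is $2\mathsf L\cdot\mathsf S+2$, where $\mathsf S$ has spin one. It gives $n+1$ with multiplicity $n+2$, and $n-1$ with multiplicity $n-2$ if $n\ge3$. For $n\ge2$ it has an $n$-dimensional kernel, which is the contribution to the tangent space of the orbit.
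\end{itemize}
So the orbits are non-degenerate minima. The bosonic ground state energy of the summand is
\[
6n^2+(n+1)(n+2)+(n-1)(n-2)=8n^2+4 .
\]
The operator $A$ from the proof of Lemma~\ref{L:canonical} is $2\sum\gamma^k\otimes\mathsf L_k+\frac32$. Its eigenvalues are $n+\frac12$ with multiplicity $n+1$, and $-(n-\frac12)$ with multiplicity $n-1$. So it is invertible, and the fermionic ground state energy is $-4\tr|A|=-(8n^2+4)$.

Thus the harmonic oscillator on the normal space to each orbit is non-negative and has a one-dimensional kernel. By Lemma~\ref{L:canonical} these kernels have canonical generators, which $\Aut(\fg)$ permutes. In particular each generator is fixed by the stabilizer of its point.

Near an orbit, an invariant section $u$ is a function on the normal space which is equivariant under the stabilizer. At normal distance $t$, its derivatives along the orbit are $O(|u|+t|\partial_\perp u|)$, so they do not contribute as $\hbar\to0$. The harmonic approximation \cite{Si}, that is, IMS localization to tubes of radius $\hbar^{2/5}$, now applies. It shows that the eigenvalues in each isotypic component converge to those of these oscillators. Lemma~\ref{L:gap} completes the proof.
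\end{proof}

\begin{lemma}\label{L:confine}
The estimate \eqref{E:confine} holds on all of $\HH(\fg)$.
\end{lemma}

\begin{proof}
By \eqref{E:IMS} and a dyadic partition of unity it suffices to prove the following. If $\mu$ is small and $\mu s^2$ is large, then $\EE_\mu(u)\ge c\mu^2s^2\|u\|^2$ for all $u$ supported in $s/2\le|X|\le2s$.

Suppose not. Then there is a sequence with $\mu\to0$, $\mu s^2\to\infty$, $\|u\|=1$ and $\EE_\mu(u)=o(\mu^2s^2)$. In particular $\|Qu\|\le C\mu s$. After passing to a subsequence there are two cases.

\emph{Case 1: $\mu^2s$ is bounded below.} By \eqref{E:H}, $\|\,|F|u\|^2\le\|Qu\|^2+Cs\le C'\mu^2s^2$. Then \eqref{E:cubic} gives $\mu\int|\kappa||u|^2=o(\mu^2s^2)$. Since
\[
\EE_\mu(u)\ \ge\ \|Qu\|^2+12\mu\int\kappa|u|^2+\tfrac14\mu^2s^2-C\mu ,
\]
we have a contradiction.

\emph{Case 2: $\mu^2s\to0$.} Dilate by $s$ and put $t=\mu s^2\to\infty$. Then $\|(Q_{\ve_a,h}+tM_a)u\|=o(t)$ for all $a$, and $h\|Q_hu\|^2\le Cht^2=C\mu^2s\to0$.

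By \eqref{E:Hh}, a limit of the measures $|u|^2dX$ is carried by $\{F=0\}\setminus\{0\}$. So it charges a stratum with $\fl\ne\fg$. Choose $\chi\in C_0^\infty(Z_\fl)$, and $\delta\to0$ so slowly that $t\delta\to\infty$ and $u'=\chi\beta_\delta u$ has norm bounded below. Then $u'$ satisfies the same two estimates.

By Proposition~\ref{P:BO}(1), $v=J^*u'$ has norm bounded below, and $\|(Q^{\fl}_{\ve_a,h}+tM_a^{\fz})v\|=o(t)$. But $Q^{\fs}_{\ve_a,h}$ anticommutes with $Q^{\fz}_{\ve_a}+tM_a^{\fz}$. So Lemma~\ref{L:BMN} for the abelian algebra $\fz$ gives
\[
\frac1{16}\sum_a\|(Q^{\fl}_{\ve_a,h}+tM_a^{\fz})v\|^2\ \ge\ t^2\|\,|z|v\|^2-Ct\|v\|^2 .
\]
As $|z|\ge\frac14$ on the support of $v$, this is again a contradiction.
\end{proof}

\subsection{End of the proof}

For an abelian algebra $\fz$, the operator $H_1$ is a harmonic oscillator. By the case $n=1$ in the proof of Lemma~\ref{L:large}, its kernel is spanned by one $O(\fz)$-invariant vector. Apply Theorem~\ref{T:glue} to each irreducible representation of the finite group $\Aut(\fg)/G$. Together with Lemmas~\ref{L:gap}, \ref{L:large} and~\ref{L:confine} it gives an isomorphism of representations
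\begin{equation}\label{E:sum1}
\CC[\mathcal N(\fg)]\ \cong\ \mathcal V\ \cong\ \bigoplus\nolimits_{[\fl]}K(\fs)^{W_\fl}.
\end{equation}

We compare this with the Bala--Carter decomposition \cite{BC}, as in \cite{KS}. Given $\rho:\su(2)\to\fg$, choose a maximal abelian subalgebra $\fz$ of its centralizer, and let $\fl$ be the centralizer of $\fz$. Then $\rho$ takes values in $\fs=[\fl,\fl]$. By maximality, $\fz$ is the center of $\fl$ and $\rho$ has zero centralizer in $\fs$. Conversely, if $\rho$ has zero centralizer in the semisimple part of a Levi subalgebra, then the center of that subalgebra is maximal abelian in the centralizer of $\rho$.

Maximal tori of the centralizer are conjugate. So $\mathcal N(\fg)$ is in natural bijection with the $G$-classes of pairs consisting of $\fl$ and an element of $\mathcal D(\fs)$, where $\mathcal D(0)$ is a point. Hence
\begin{equation}\label{E:sum2}
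\CC[\mathcal N(\fg)]\ \cong\ \bigoplus\nolimits_{[\fl]}\CC[\mathcal D(\fs)]^{W_\fl}.
\end{equation}

In both sums, the part belonging to the $\Aut(\fg)$-orbit of $\fl$ is obtained from a representation of $\Aut(\fs)$ in the same way. One pulls it back to the stabilizer of $\fl$, induces to $\Aut(\fg)$, and takes $G$-invariants. By induction on $\dim\fg$, the parts with $\fl\ne\fg$ in \eqref{E:sum1} and \eqref{E:sum2} are therefore isomorphic. Cancelling them gives $K(\fg)\cong\CC[\mathcal D(\fg)]$. With Lemma~\ref{L:inv} this proves Theorem~\ref{T:main}(1). \hfill$\square$

\begin{remark}
Theorem~\ref{T:glue} and Lemma~\ref{L:confine} determine the limit of every eigenvalue of $\mu^{-1}H_\mu$, not only of the lowest ones. For $\su(N)$ the limit is the spectrum of non-interacting particles in a harmonic well, with one sector for each partition of $N$ and with the center of mass removed.
\end{remark}

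\section{Proof of Theorem \ref{T:main} for $d=3,5$}\label{S:low}

\subsection{The deformation}

For $d=3,5$ there is an orthogonal complex structure $\tau$ on $S$ which commutes with all $\gamma^i$. Fix a unit vector $\ve$ with $\gamma^d\ve=\ve$. Then
\[
S=S_-\oplus S_0\oplus S',
\]
where $S_-$ is the $(-1)$-eigenspace of $\gamma^d$, $S_0$ is spanned by $\ve$ and $\tau\ve$, and $\dim S'=d-3$. All three summands are $\tau$-invariant. Let $\tau_-,\tau_0,\tau'$ be the corresponding parts of $\tau$.

The vectors $\gamma^i\ve$, $i<d$, form an orthonormal basis of $S_-$. So the equation $\gamma(\Omega v)\ve=\tau\gamma(v)\ve$ defines a complex structure $\Omega$ on $\RR^{d-1}$. We set $\Omega e_d=0$. The spin lift of $\Omega$ satisfies $\hat\Omega\ve=-\frac{d-1}4\tau\ve$. Put $\hat T=\hat\Omega+\frac{d-1}4\tau$. Then $\hat T$ commutes with $\tau$, vanishes on $S_0$ and equals $\tau$ on $S_-$. Since $\tr(\tau\hat\Omega)=0$, we get
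\[
\hat T=\tau_-+2\tau' .
\]
The pair $(\Omega,\hat T)$ generates a circle in $\mathcal A$. Its self-adjoint generator is
\[
N=\la\Omega X,p\ra+\ii\sigma(\hat T\otimes1).
\]

Let $M$ be the mass term with $\eta_i=-\tau\gamma^i\ve$ for $i<d$ and $\eta_d=2\tau\ve$. Both $Q=Q_\ve$ and $M$ commute with $N$. Fix $c\le0$ and let a subscript $c$ denote the eigenspace $N=c$.

The first term of \eqref{E:QM} is $-2\la\Omega X,p\ra$. The second is
\[
4\sum_{j<l<d}\Omega_{lj}\la F_{jl},X_d\ra-2\sum_{i<d}\la F_{id},(\Omega X)_i\ra=0 .
\]
Hence on $\HH(\fg)_c$ the anticommutator $[Q_h,M]_+$ equals a constant matrix $C_c$, independent of $h$. Therefore
\begin{equation}\label{E:lowsquare}
(Q_h+M)^2=Q_h^2+\sum_{i<d}|X_i|^2+4|X_d|^2+C_c\qquad\text{on }\HH(\fg)_c,\quad0<h\le\infty .
\end{equation}
This gives \eqref{E:confine}. It also shows that $Q_h+M$ has compact resolvent on $\HH(\fg)_c$.

\begin{lemma}\label{L:index}
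The index of $Q_h+M$ on $\HH(\fg)_c$ is independent of $h\in(0,\infty]$. It equals the index of $Q^\mo+M^\mo$ on $\HH^\mo_c$.
\end{lemma}

\begin{proof}
For any $\lambda>0$, the index is the number of even minus the number of odd eigenvalues of \eqref{E:lowsquare} below $\lambda$. These eigenvalues are upper semicontinuous in $h^{-1}\in[0,\infty)$, since $C_0^\infty$ is a common core. They are lower semicontinuous, since by \eqref{E:lowsquare} and local ellipticity a sequence with bounded norm, bounded energy and bounded $h^{-1}$ is precompact in $L^2$. So the index is constant.

The model operator has compact resolvent on $\HH^\mo_c$, by \eqref{E:lowsquare} for each $\fz$ and because $\dim K(\fs)<\infty$. The second claim now follows from Theorem~\ref{T:glue}, applied to the group generated by the circle and the grading.
\end{proof}

\begin{lemma}\label{L:free}
Let $V\ne0$ be a Euclidean space and let $c\le0$. The kernel of $D+M$ on $L^2(V^d,\FF(V))_c$ is zero unless $d=5$ and $c=0$. In that case it is spanned by one even $O(V)$-invariant vector.
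\end{lemma}

\begin{proof}
The full kernel is a graded tensor power of the kernel for $V=\RR$, and $N$ is additive. Let $V=\RR$ and $\ell=\la\Omega X,p\ra$. By \eqref{E:QM},
\[
(D+M)^2=\Big(\sum_{i<d}(p_i^2+X_i^2)-2\ell\Big)-4\ii\sigma(\tau_-)+\big(p_d^2+4X_d^2\big)+4\ii\sigma(\tau_0).
\]
On each $\tau$-invariant plane, $\ii\sigma(\tau)$ has eigenvalues $\pm\frac12$. So the four commuting summands have lowest eigenvalues $d-1$, $-(d-1)$, $2$ and $-2$. On the lowest eigenspace of the first summand $\ell\ge0$, with equality only for the Gaussian. Thus on the kernel
\[
N=\ell+\tfrac{d-1}4+2\ii\sigma(\tau') .
\]
For $d=3$ this is at least $\frac12$. For $d=5$ it is non-negative, and it vanishes on a single line. That line is a Gaussian times the ground line of $-\tau_-+\tau_0+\tau'=\gamma^5\tau$.

This ground line is preserved by the semisimple group $\mathrm{Spin}(4)$, which must act on it trivially. Since $-1\in\mathrm{Spin}(4)$, the line is even. Finally, $O(V)$ is generated by reflections, and a reflection acts as the grading of one tensor factor.
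\end{proof}

\subsection{End of the proof}

We use induction on $\dim\fg$. So $K(\fs)=0$ unless $\fl=\fg$ or $\fl$ is a Cartan subalgebra $\ft$, and
\[
\HH^\mo=K(\fg)\oplus L^2\big(\ft^d,\FF(\ft)\big)^{W_\ft}.
\]
Apply Lemma~\ref{L:free} to $V=\fg$ and to $V=\ft$. It shows that the index on $\HH(\fg)_c$ at $h=\infty$ equals the index of the model operator on the second summand. By Lemma~\ref{L:index}, the even and odd parts of $K(\fg)_c$ have equal dimensions. By Lemma~\ref{L:inv} the odd part is zero. So $K(\fg)_c=0$ for all $c\le0$.

By Lemma~\ref{L:inv} again, $N$ acts on $K(\fg)$ as $\frac{d-1}4\,\ii\sigma(\tau\otimes1)$. We have shown that this operator is strictly positive on $K(\fg)$. The same holds with $-\tau$ in place of $\tau$. Hence $K(\fg)=0$, which proves Theorem~\ref{T:main}(2). \hfill$\square$

\end{document}
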